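# Fisher-Hartwig asymptotics for families of non-Hermitian random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Fisher-Hartwig asymptotics for the joint fractional moments of determinants $\det(D_a+X_a)$. The $D_a$ are general bounded deterministic matrices. The $X_a$ are mutually correlated, and each has i.i.d. complex entries, not necessarily Gaussian. The formula has three applications:
(i) along non-Hermitian dynamics, the characteristic polynomial converges to a Gaussian multiplicative chaos in dimension $2+1$, in the whole subcritical phase;
(ii) this holds for general entry processes, and for matrix Brownian motion with a general initial matrix;
(iii) random determinants produce Gaussian multiplicative chaos in every dimension.

## 1. Introduction

Joint moments of the form
$$\mathbb E\Big[\prod_{a=1}^n|\det(D_a+X_a)|^{\gamma_a}\Big]\qquad(D_a\text{ deterministic},\ X_a\text{ random})$$
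govern the large values of characteristic polynomials. If all the $X_a$ equal one Ginibre matrix and $D_a=-z_a$, this moment is a planar analogue of a Toeplitz determinant with root singularities. Its asymptotics were found by Webb and Wong [WW] for $n=1$. Bourgade, Dubach, Hartung and Keles [BDHK] treated every $n$, for general random normal matrices, and deduced convergence to a Gaussian multiplicative chaos (GMC).

The determinantal structure behind these works is lost once the matrix moves. Let $G_t$ be the stationary Ornstein-Uhlenbeck process, with $\mathbb E[G_t(i,j)\overline{G_s(i,j)}]=e^{-|t-s|/2}/N$. Bourgade, Cipolloni and Huang [BCH] showed that $\log|\det(G_t-z)|$ fluctuates on $\mathbb D\times\mathbb R$ like a Gaussian field $h$ with covariance $-\frac14\log\Delta$, where
$$\Delta\big((z,t),(w,s)\big)=(1-e^{-|t-s|})(1-|z|^2)+|z-e^{-|t-s|/2}w|^2.\tag{1.1}$$
The remark on dynamics in [BDHK, Section 1.2] asks whether powers of the determinant converge to a three-dimensional chaos. A special case of our results answers this question.

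**Theorem.** *For distinct points $x_a=(z_a,t_a)\in\mathbb D\times\mathbb R$ and exponents $\gamma_a>0$,*
$$\mathbb E\Big[\prod_a|\det(G_{t_a}-z_a)|^{\gamma_a}\Big]\sim\prod_ae^{\frac{\gamma_a}2N(|z_a|^2-1)}N^{\frac{\gamma_a^2}8}\frac{(2\pi)^{\gamma_a/4}}{\mathrm G(1+\frac{\gamma_a}2)}\prod_{a<b}\Delta(x_a,x_b)^{-\frac{\gamma_a\gamma_b}4},$$
*where $\mathrm G$ is the Barnes function. For $0<\gamma<4$, on compact subsets of $\mathbb D\times\mathbb R$, the measure*
$$\frac{|\det(G_t-z)|^\gamma}{\mathbb E|\det(G_t-z)|^\gamma}\,\mathrm d^2z\,\mathrm dt$$
*converges in distribution to the GMC of $h$ with parameter $\gamma$.*

For $\gamma\ge2\sqrt2$ no fixed time slice is subcritical, so this convergence cannot be obtained by integrating static results in time.

### 1.1 Fisher-Hartwig asymptotics

Write $\langle\cdot\rangle=N^{-1}\mathrm{Tr}$. We consider $N\times N$ matrices $A_a=D_a+X_a$, $1\le a\le n$, under two assumptions.

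* **(A1) Entries.** The vectors $(\sqrt NX_a(i,j))_{a\le n}$, $1\le i,j\le N$, are independent copies of a vector $\xi\in\mathbb C^n$. It satisfies $\mathbb E\xi_a=\mathbb E\xi_a\xi_b=0$, $\mathbb E|\xi_a|^2=1$ and $\mathbb E|\xi_a|^k\le C_k$ for all $k$.
* **(A2) Bulk.** We have $\|D_a\|\le C_0$, and the equation $\langle(D_aD_a^*+\eta_a^2)^{-1}\rangle=1$ has a solution $\eta_a\ge1/C_0$.

The law of $\xi$ may be discrete or degenerate, and may depend on $N$. Put
$$\rho_{ab}=\mathbb E\xi_a\bar\xi_b,\qquad\kappa_{ab}=\mathbb E|\xi_a|^2|\xi_b|^2-1-|\rho_{ab}|^2.$$
To a matrix $A$ and a number $\eta>0$ we associate
$$H=(AA^*+\eta^2)^{-1},\qquad P=\eta H,\qquad\tilde P=\eta(A^*A+\eta^2)^{-1},\qquad R=A^*H.$$
A subscript $a$ means that $(A,\eta)=(D_a,\eta_a)$. With $r=\langle R_aR_b^*\rangle$, $p=\langle P_aP_b\rangle$, $\tilde p=\langle\tilde P_a\tilde P_b\rangle$ and $\rho=\rho_{ab}$, define
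$$Y_{ab}=\begin{pmatrix}\rho r&\rho p\\ \bar\rho\tilde p&\bar\rho\bar r\end{pmatrix},\qquad\Delta_{ab}=\det(1-Y_{ab})=|1-\rho r|^2-|\rho|^2p\tilde p.\tag{1.2}$$
Finally, let
$$q_{ab}=\frac1{N^2}\sum_{i,j}(P_a)_{ii}(P_b)_{ii}(\tilde P_a)_{jj}(\tilde P_b)_{jj},\qquad\Phi_a=\log\det(D_aD_a^*+\eta_a^2)-N\eta_a^2,$$
$$\mathcal A_a=e^{\frac{\gamma_a}2\Phi_a}\Big(\frac N{\langle H_a^2\rangle}\Big)^{\frac{\gamma_a^2}8}\frac{(2\pi)^{\gamma_a/4}}{\mathrm G(1+\frac{\gamma_a}2)}.$$

**Theorem 1.1 (General families).** *Fix $n$, $\gamma_1,\dots,\gamma_n>0$ and $\mathfrak s\in(0,1]$. There is $c>0$ such that, uniformly under (A1), (A2) and $\min_{a\ne b}\Delta_{ab}\ge N^{-1+\mathfrak s}$,*
$$\mathbb E\Big[\prod_a|\det A_a|^{\gamma_a}\Big]=\prod_a\mathcal A_a\,e^{\frac{\gamma_a(\gamma_a-2)}8\kappa_{aa}q_{aa}}\prod_{a<b}\Delta_{ab}^{-\frac{\gamma_a\gamma_b}4}e^{\frac{\gamma_a\gamma_b}4\kappa_{ab}q_{ab}}\,\big(1+\mathrm O(N^{-c})\big).$$

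For $D_a=-z_a$ we have $\eta_a^2=1-|z_a|^2$, $H_a=1$, $r=\bar z_az_b$, $p=\tilde p=\eta_a\eta_b$ and $q_{ab}=\eta_a^2\eta_b^2$. If moreover $\rho_{ab}=e^{-|t_a-t_b|/2}$, then (1.2) becomes (1.1).

**Remark 1.2 (Earlier work).** The closest result is due to Cipolloni and Landon [CL]. They obtained this formula, and the subcritical chaos, for a single i.i.d. matrix and scalar shifts, where $\Delta_{ab}=|z_a-z_b|^2$. Theorem 1.1 recovers their formula for complex entries and positive exponents by a different proof. Several correlated matrices and general deformations are new here. Integer moments of deformed Ginibre matrices are accessible through duality formulas [FR, LZ, MO].

**Remark 1.3 (Scope).** We do not treat real matrices or complex exponents, which appear in [CL]. Nor do we treat the general potentials and linear statistics of [BDHK], the edge, or the critical chaos, which [CFG] obtains for one i.i.d. matrix.

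### 1.2 Gaussian multiplicative chaos

Kahane's theory [Kah] defines the exponential of a logarithmically correlated field, and Webb [Web] connected it with random matrices. Space-time chaos for unitary and Hermitian dynamics was obtained in [BF, Kel]. In all the random matrix works cited so far, the limiting measure lives in dimension one or two. The next theorem has no such restriction.

Let $\mathcal X\subset\mathbb R^d$ be compact and let $\sigma$ be a finite measure on $\mathcal X$. Consider $A(x)=D_N(x)+X_N(x)$, $x\in\mathcal X$, with $D_N$ continuous. The entries of $\sqrt NX_N$ are independent copies of a fixed measurable random field $\xi$ with continuous covariance.

**Theorem 1.4 (Convergence to a GMC).** *Assume that (A1) and (A2) hold uniformly on $\mathcal X$, and that $Y(x,y)$ and $q(x,y)$ converge pointwise as $N\to\infty$. Assume also that $\Delta\ge\Delta_0$ for a fixed continuous function $\Delta_0$, positive off the diagonal, with*
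$$\iint\Delta_0(x,y)^{-\alpha}\,\mathrm d\sigma(x)\,\mathrm d\sigma(y)<\infty$$
*for some $\alpha>0$. Then for $0<\gamma<\sqrt{8\alpha}$,*
$$\mu_N(\mathrm dx)=\frac{|\det A(x)|^\gamma}{\mathbb E|\det A(x)|^\gamma}\,\sigma(\mathrm dx)$$
*converges in distribution, for the weak topology, to the GMC with parameter $\gamma$, reference measure $\sigma$ and covariance $\mathcal C=\lim_N\frac14(-\log\Delta+\kappa q)$.*

**Corollary 1.5.** *The convergence holds, with $\sigma$ the Lebesgue measure, in the following cases.*

1. *(General dynamics.) $A(z,t)=X_t-z$ with $|z|<1$ on $\mathcal X$, the entry process has covariance $e^{-|t-s|/2}$, and $\gamma<4$.*
2. *(General initial matrix.) $A(z,t)=D_N+B_t-z$, where $B_t$ is matrix Brownian motion with entry variance $t/N$, and $\gamma<4$. Here $D_N$ is bounded and converges in $*$-moments. On $\mathcal X$ we require $t\langle((D_N-z)(D_N-z)^*+c)^{-1}\rangle\ge1$ for some $c>0$.*
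3. *(Every dimension.) $D_N=0$, the field $\xi$ on $\mathbb R^d$ is complex Gaussian with covariance $e^{-|x-y|^2/2}$, and $\gamma<2\sqrt d$. The limiting covariance is $-\frac14\log(1-e^{-|x-y|^2})$.*

The first case includes the Ornstein-Uhlenbeck process started from an i.i.d. matrix. It also includes matrices with entries uniform on $\{\pm1,\pm\mathrm i\}/\sqrt N$, each resampled at rate $1/2$.

### 1.3 Outline

The proof of Theorem 1.1 has four steps.

1. For a deformed Gaussian matrix with many more columns than rows, a maximum principle shows that the first two moments of the Gram determinant determine its fractional moments. A square matrix reduces to this case after its smallest singular values are set to zero. The resulting rows of pure noise produce the Barnes function (Section 2).
2. Along a Brownian interpolation, regularized log-determinants are approximate martingales. Their brackets solve the Riccati equation $\dot Y=Y^2$ (Section 3).
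3. Moment matching reduces general entries to entries with a small Gaussian part (Section 4).
4. At the end of the interpolation the determinants decouple, because their lowest singular vectors are nearly orthogonal (Section 5).

The first step replaces both the determinantal analysis of [BDHK] and the relaxation of Dyson Brownian motion used in [CL]. Step 2 uses random characteristics as in [vSW]. The two-resolvent flow, and its use to bound overlaps, follow [CES, BCH]. Step 3 adapts [TV] and the interpolation of [KY]. Section 6 proves Theorem 1.4, with a barrier as in [Ber].

### 1.4 Notations and conventions

We write $\nu_a=\gamma_a/2$, and $[M,M']$ for the bracket of two martingales. An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $\mathrm O(N^{-k})$ for all $k$. A random variable is *negligible* if its $L^1$ norm is $\mathrm O(N^{-k})$ for all $k$. It is *moderate* if each of its moments is bounded by a power of $N$. Thus a moderate variable is negligible on the complement of an overwhelming event. We also use the resolvent
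$$\mathcal G=\begin{pmatrix}-\mathrm i\eta&A\\A^*&-\mathrm i\eta\end{pmatrix}^{-1}=\begin{pmatrix}\mathrm iP&R^*\\R&\mathrm i\tilde P\end{pmatrix}.$$

## 2. Preliminaries on a single determinant

Let $A$ have $N-m$ rows and $N$ columns, and let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $AA^*$. For $B$ with independent standard complex Gaussian entries and $\nu\ge0$, set
$$u_\nu(t,A)=\mathbb E\det\big((A+\sqrt tB)(A+\sqrt tB)^*\big)^\nu.$$
Let $\mathsf L=\sum\partial_{A_{ij}}\bar\partial_{A_{ij}}$, $\Box=\mathsf L-\partial_t$ and $|\nabla F|^2=\sum|\partial_{A_{ij}}F|^2$. Then $\Box u_\nu=0$, and $\Box e^F=e^F(\Box F+|\nabla F|^2)$ for real $F$. With $H=(AA^*+s)^{-1}$, differentiation gives
$$\mathsf L\log\det(AA^*+s)=(m+s\,\mathrm{Tr}H)\,\mathrm{Tr}H,\qquad|\nabla\log\det(AA^*+s)|^2=\mathrm{Tr}H-s\,\mathrm{Tr}H^2.\tag{2.1}$$

### 2.1 Integer and fractional moments

We begin with two duality formulas of the type found in [FR, LZ].

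**Lemma 2.1.** *We have*
$$u_1=\frac1{m!}\int_0^\infty y^me^{-y}\det(AA^*+ty)\,\mathrm dy,\qquad\frac{u_2}{u_1^2}=\frac{\mathbf{Var}(y)}{m+1},$$
*where bold symbols refer to the probability measure proportional to the integrand.*

*Proof.* Let $F(s)=\det(AA^*+s)$ and $\mathcal L=s\partial_s^2+(m+1)\partial_s$. By (2.1), $\mathsf LF=\mathcal LF$. Since $(s_1-s_2)\mathrm{Tr}(AA^*H_1H_2)=s_1\mathrm{Tr}H_1-s_2\mathrm{Tr}H_2$, the operator $\mathsf L$ acts on $(s_1-s_2)F(s_1)F(s_2)$ as $\mathcal L_1+\mathcal L_2$. Checking on monomials, every polynomial $f$ satisfies
$$e^{t\mathcal L}f(0)=\int_0^\infty f(ty)\frac{y^me^{-y}}{m!}\mathrm dy,\qquad(e^{t\mathcal L}f)'(0)=\int_0^\infty f(ty)\frac{y-m-1}{t(m+1)}\frac{y^me^{-y}}{m!}\mathrm dy.$$
The first identity gives $u_1$. For $u_2$, evolve $(s_1-s_2)F(s_1)F(s_2)$, apply $\partial_{s_1}$ at the origin, and symmetrize in $y_1,y_2$. ∎

**Lemma 2.2.** *For $m\ge m_0(\nu)$, uniformly in $A$ and $t>0$,*
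$$\log u_\nu=\nu\log u_1+\tbinom\nu2\log(u_2/u_1^2)+\mathrm O(m^{-1/2}\log N).$$

*Proof.* Put $\ell=\log u_1$ and $v=\log(u_2/u_1^2)$. The law of $y$ is a mixture of Gamma laws of shape at most $N+1$, so $0\le v\le2\log(N+2)$. With $f_j=(\lambda_j+ty)^{-1}$,
$$\partial_{\lambda_j}\ell=\mathbf Ef_j,\qquad\partial_{\lambda_j}v=\frac{\mathbf{Cov}\big((y-\mathbf Ey)^2,f_j\big)}{\mathbf{Var}(y)}.$$
The log-density of $y$ has second derivative at most $-m/y^2$. The Brascamp-Lieb inequality [BL] therefore gives
$$\mathbf{Var}f_j\le m^{-1}\mathbf E(yf_j')^2\le m^{-1}\mathbf Ef_j^2.$$
Log-concave laws have bounded kurtosis, so Cauchy-Schwarz yields $|\partial_{\lambda_j}v|\le Cm^{-1/2}\partial_{\lambda_j}\ell$. Hence $|\nabla v|\le Cm^{-1/2}|\nabla\ell|$.

The equations $\Box u_1=\Box u_2=0$ read $\Box\ell=-|\nabla\ell|^2$ and $\Box v=2|\nabla\ell|^2-|2\nabla\ell+\nabla v|^2$. For $U=e^{\nu\ell+\beta v}$ with $\beta$ bounded, it follows that
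$$\Box U=\big(\nu^2-\nu-2\beta+\mathrm O(m^{-1/2})\big)|\nabla\ell|^2\,U.$$
For $\beta=\binom\nu2\pm C'm^{-1/2}$, we obtain a supersolution and a subsolution of the heat equation. Both have polynomial growth and equal $\det(AA^*)^\nu$ at $t=0$ when $A$ has full rank. By Itô's formula they enclose $u_\nu$. ∎

### 2.2 Square matrices

From now on $A$ is square.

**Lemma 2.3.** *We have $0\le\partial_{\lambda_j}\log u_\nu\le\nu\min(1/t,1/\lambda_j)$.*

*Proof.* By unitary invariance, take $A$ diagonal. Condition on all rows but the $j$th, and let $\mathsf c$ be the vector of cofactors of that row. The conditional moment is
$$(t|\mathsf c|^2)^\nu\,\psi\Big(\frac{\lambda_j|\mathsf c_j|^2}{t|\mathsf c|^2}\Big),\qquad\psi(x)=\mathbb E|\sqrt x+B_{11}|^{2\nu}.$$
Now $\psi(x)=\mathbb E\,c_{\mathsf P}$, where $\mathsf P$ is Poisson with mean $x$ and $c_k=\Gamma(k+1+\nu)/k!$. Therefore $\psi'=\nu\mathbb E[c_{\mathsf P}/(\mathsf P+1)]$ and $x\psi'=\nu\mathbb E[c_{\mathsf P-1}\mathbf 1_{\mathsf P\ge1}]$. Both lie in $[0,\nu\psi]$. ∎

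**Proposition 2.4.** *Let $s>0$, $H=(AA^*+s)^{-1}$, $\mathsf h=s^2\mathrm{Tr}H^2$ and $\mathsf b=s\,\mathrm{Tr}H-s/t$. Assume that $1+|\mathsf b|\le c\sqrt{\mathsf h}$ for a small constant $c$, and that $m_0\le m<N$. Then*
$$u_\nu=\frac{(2\pi)^{\nu/2}}{\mathrm G(1+\nu)}\,\frac{\det(AA^*+s)^\nu e^{-\nu s/t}}{(t^2\mathrm{Tr}H^2)^{\nu^2/2}}\,\exp\mathrm O\Big(\frac{\log N}{\sqrt m}+\frac{\lambda_1+\dots+\lambda_m}t+\frac{1+|\mathsf b|}{\sqrt{\mathsf h}}\Big).$$

*Proof.* Take $A$ diagonal and set $\lambda_1,\dots,\lambda_m$ to zero. By Lemma 2.3 this changes $\log u_\nu$ by $\mathrm O(\sum_{j\le m}\lambda_j/t)$. The corresponding $m$ rows are now pure noise. Let $A'$ consist of the other rows of $A$. Expose the noise rows last, and take successive distances to the span of the preceding rows, as in [Goo]. The moment becomes
$$u_\nu(t,A')\,t^{m\nu}\prod_{k=1}^m\frac{\Gamma(k+\nu)}{\Gamma(k)}.$$
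By the asymptotics of the Barnes function, the logarithm of the product is $\alpha_m\nu+\beta_m\nu^2-\log\mathrm G(1+\nu)+\mathrm O(1/m)$ for some numbers $\alpha_m,\beta_m$.

The linear functional $f\mapsto f(\nu)-\nu f(1)-\binom\nu2(f(2)-2f(1))$ annihilates $\nu$ and $\nu^2$. Since $\mathrm G(2)=\mathrm G(3)=1$, Lemma 2.2 for $A'$ gives, up to the first two error terms,
$$u_\nu=\frac{u_1^\nu\,(u_2/u_1^2)^{\binom\nu2}}{\mathrm G(1+\nu)}.$$

It remains to apply Laplace's method to Lemma 2.1 for the square matrix. Let $\phi(y)=\log\det(AA^*+ty)-y$ and $y_0=s/t$. Then $y_0\phi'(y_0)=\mathsf b$ and $y_0^2\phi''(y_0)=-\mathsf h$. The ratio $\phi''(y)/\phi''(y_0)$ lies between $1$ and $(y_0/y)^2$. Substituting $y=y_0(1+x/\sqrt{\mathsf h})$, we find
$$u_1=e^{\phi(y_0)}\sqrt{2\pi y_0^2/\mathsf h},\qquad u_2/u_1^2=y_0^2/\mathsf h,\tag{2.2}$$
with relative errors $\mathrm O((1+|\mathsf b|)/\sqrt{\mathsf h})$. ∎

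### 2.3 A priori bounds

**Lemma 2.5.** *(i) For all $s\ge0$, $u_\nu(t,A)\ge\det(AA^*+s)^\nu e^{-\nu s/t}$.*

*(ii) Let $X$ have independent centered entries with $\mathbb E|X_{ij}|^2=t$ and $\mathbb E|X_{ij}|^k\le C_kt^{k/2}$ for all $k$. For each integer $k\ge1$ there is $C$ such that $\mathbb E|\det(A+X)|^{2k}\le N^Cu_1(t,A)^k$.*

*Proof.* (i) Let $\Phi(t,A)=\max_{s\ge0}(\log\det(AA^*+s)-s/t)$. The maximizer satisfies $s\le Nt$ and $AA^*+s\ge t$, so $\Phi$ is locally semiconvex. Freezing $s$ at the maximizer gives a smooth function touching $\Phi$ from below. By (2.1), its image under $\Box$ at the touching point is $s((\mathrm{Tr}H)^2-t^{-2})=0$.

Thus $\Box\Phi\ge0$ in the sense of distributions, and $\Phi(t,A)\le\mathbb E\Phi(t',A+\sqrt{t-t'}B)$ for $t'<t$. Letting $t'\to0$ gives $\Phi(t,A)\le\mathbb E\log|\det(A+\sqrt tB)|^2$. Jensen's inequality concludes.

(ii) Let $Z_I$ be the conditional mean of $|\det(A+X)|^2$ given the rows in $I$. By multilinearity and the Cauchy-Binet formula,
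$$Z_I=\sum_{S\subset I^c}t^{|S|}\,|S|!\,\mathrm{Gram}(S^c).$$
Here $\mathrm{Gram}(S^c)$ is the Gram determinant of the rows outside $S$, with unrevealed rows replaced by their means. In particular $Z_\emptyset=u_1(t,A)$.

For $i\notin I$, we have $Z_{I\cup\{i\}}=\mathsf q_i(A_i+X_i)$ for a nonnegative Hermitian form $\mathsf q_i$ in the $i$th row. The same formula gives
$$t\|\mathsf q_i\|\le\sum_{S\ni i}t^{|S|}(|S|-1)!\,\mathrm{Gram}(S^c).$$
Summing, $\sum_{i\notin I}t\|\mathsf q_i\|\le Z_I$. We may therefore always reveal next a row with $t\|\mathsf q_i\|\le Z_I/|I^c|$.

We have $Z_I=\mathsf q_i(A_i)+t\,\mathrm{Tr}\,\mathsf q_i$. The standard moment bounds for linear and quadratic forms [BS, Lemma B.26] bound the conditional $L^k$ norms of $Z_{I\cup\{i\}}-Z_I$ by
$$C\big(\sqrt t\,|\mathsf q_iA_i|+t\|\mathsf q_i\|_{\rm HS}\big)\le C(t\|\mathsf q_i\|Z_I)^{1/2}\le CZ_I|I^c|^{-1/2}.$$
This increment is centered, so each step multiplies the $k$th moment by at most $1+C/|I^c|$. ∎

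By (2.2), $u_1(1/N,D_a)\asymp\sqrt Ne^{\Phi_a}$. Also $u_1$ is a polynomial in $t$ of degree $N$ with nonnegative coefficients, so adding at most $N^{-2}$ to $t=1/N$ changes it by a bounded factor. Lemma 2.5 then shows that, for $0\le t',s\le N^{-2}$,
$$u_{\nu_a}(t',A_a)/\mathcal A_a\quad\text{and}\quad\det(A_aA_a^*+s)^{\nu_a}/\mathcal A_a\quad\text{are moderate.}\tag{2.3}$$

## 3. Nonsingular statistics

Let $\tau_*=N^{-\varepsilon}$, with $\varepsilon>0$ small, and let $\theta_1\in\{0,1-\tau_*\}$. Let $(X'_a)$ satisfy (A1) with covariance $\rho$. Independently, let $B_a$ be matrix Brownian motions whose entries are circular, with covariance $\theta\rho_{ab}/N$ at time $\theta$. We study
$$A_a(\theta)=D_a+\sqrt{\theta_1}X_a'+B_a(\theta)-B_a(\theta_1),\qquad\theta_1\le\theta\le1,$$
with its filtration $\mathcal F_\theta$. The case $\theta_1=0$ is the Gaussian model.

### 3.1 Characteristics

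Fix a *lifetime* $T$ with $|T-1|\le\tau_*/2$, and write $\tau=T-\theta$. Let $\eta_a^T$ solve $T\langle(D_aD_a^*+\eta^2)^{-1}\rangle=1$. The function $s\mapsto1/\langle(D_aD_a^*+s)^{-1}\rangle$ has derivative at least one, so $\eta_a^T=\eta_a+\mathrm O(|T-1|)$. Let $Y^T$ be the matrix (1.2) computed with $\eta_a^T,\eta_b^T$, and put
$$\bar g_a=\eta_a^T/T,\qquad\bar Y(\theta)=Y^T(1-\theta Y^T)^{-1},\qquad\delta(\theta)=\det(1-\theta Y^T).$$
Then $\bar Y'=\bar Y^2$ and $\mathrm{Tr}\bar Y=-(\log\delta)'$.

For any $(A,\eta)$ we have $\langle RR^*\rangle+\langle P^2\rangle=\langle RR^*\rangle+\langle\tilde P^2\rangle=\langle H\rangle$. By Cauchy-Schwarz, any matrix of the form (1.2) therefore satisfies
$$\|Y\|\le|r|+\max(p,\tilde p)\le(\langle H_a\rangle\langle H_b\rangle)^{1/2}.\tag{3.1}$$
Thus $\|Y^T\|\le1/T$, and each eigenvalue $y$ of $Y^T$ obeys $|1-\theta y|\ge\max(\tau/T,|1-Ty|/2)$. It follows that
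$$\|\bar Y\|\le1/\tau,\qquad\delta(\theta)\ge\delta(T)/4,\qquad|\mathrm{Tr}\bar Y|\le C/\delta(T).\tag{3.2}$$
For $a=b$ the eigenvalues are $1/T$ and $1/T-2p$, with $p\ge c$. Hence $\delta_{aa}(\theta)\asymp\tau$, and the upper right entry of $\bar Y_{aa}$ is $p/\delta_{aa}(\theta)\asymp1/\tau$.

Define the random characteristic by
$$\eta_a(\theta_1)=(T-\theta_1)\bar g_a,\qquad\eta_a'(\theta)=-g_a(\theta),\qquad g_a(\theta)=\langle P_a(\theta)\rangle.$$
Quantities with argument $\theta$ are evaluated at $(A_a(\theta),\eta_a(\theta))$. Let $\log^3N+(1-\theta_1)^{-1}\le\Lambda\le N^{1/100}$, and assume that w.o.p., for all $a,b$,
$$|g_a(\theta_1)-\bar g_a|+\|Y_{ab}(\theta_1)-\bar Y_{ab}(\theta_1)\|\le\frac\Lambda{N\log N}.\tag{3.3}$$
For $\theta_1=0$ the left side vanishes. The other case is checked in Lemma 4.2.

**Proposition 3.1.** *W.o.p., for all $\theta\in[\theta_1,1]$ with $\tau\ge\Lambda^3/N$,*
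$$|g_a(\theta)-\bar g_a|+\Big|\frac{\eta_a(\theta)}\tau-\bar g_a\Big|\le\frac{C\Lambda}{N\tau},\qquad\|Y_{ab}(\theta)-\bar Y_{ab}(\theta)\|\le\frac{C\Lambda}{N\tau^2},\tag{3.4}$$
$$p_{ab}(\theta)+\tilde p_{ab}(\theta)\le C\Lambda\Big(\frac1{\delta_{ab}(T)}+\frac1{N^2\tau^3}\Big).\tag{3.5}$$

*Proof.* The equation $\eta'=-g$ cancels the Itô drift of $\mathcal G$. Therefore
$$\mathrm dP=-P\,\mathrm dB\,R-R^*\mathrm dB^*P,\quad\mathrm d\tilde P=-R\,\mathrm dB\,\tilde P-\tilde P\,\mathrm dB^*R^*,\quad\mathrm dR=-R\,\mathrm dB\,R+\tilde P\,\mathrm dB^*P.$$
We use that a continuous martingale with bracket at most $V$ stays below $\sqrt V\log N$ w.o.p., on each dyadic range of $\tau$. A term $\langle S\,\mathrm dB\rangle$ has bracket rate $N^{-2}\langle SS^*\rangle$, and all blocks of $\mathcal G$ have norm at most $1/\eta$.

*One resolvent.* Stop the process when $g$ or $\eta/\tau$ leaves $[\bar g/2,2\bar g]$. Until then, $g$ is a martingale with bracket rate at most $C/(N^2\tau^3)$. Hence
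$$|g-\bar g|\le\frac\Lambda{N\log N}+\frac{C\log N}{N\tau}.$$
Integration gives $|\eta-\tau\bar g|\le C\Lambda/N$. So the stopping time is not reached, and the first bound in (3.4) follows.

*Two resolvents.* We have $\mathrm dB_a\,S\,\mathrm dB_b^*=\rho\langle S\rangle\mathrm d\theta$ and $\mathrm dB_a^*\,S\,\mathrm dB_b=\bar\rho\langle S\rangle\mathrm d\theta$. The drifts of $r,p,\tilde p$ are thus $\rho r^2+\bar\rho p\tilde p$, $p\,\mathrm{Tr}Y$ and $\tilde p\,\mathrm{Tr}Y$. In matrix form,
$$\mathrm dY=Y^2\mathrm d\theta+\mathrm d\mathcal N,$$
where $\mathcal N$ is a martingale with bracket rate at most $C/(N^2\tau^5)$. So $\|\mathcal N\|\le C\log N/(N\tau^2)$.

The difference $E=Y-\bar Y$ solves $\mathrm dE=(\bar YE+EY)\mathrm d\theta+\mathrm d\mathcal N$. By (3.1) and (3.2), $\|Y\|+\|\bar Y\|\le2/\tau+C\Lambda/(N\tau^2)$. An error present at $\tau'>\tau$ is therefore amplified by at most $C(\tau'/\tau)^2$. Gronwall's lemma gives the second bound in (3.4).

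*Overlaps.* The martingale part of $p$ has bracket rate at most $Cp/(N^2\tau^4)$. Indeed $\langle P_a^2P_b^2\rangle\le\|P_a\|\|P_b\|\,p$. By (3.4), $e^{-\int_{\theta_1}^\theta\mathrm{Tr}Y}\asymp\delta(\theta)/\delta(\theta_1)$. Hence
$$\mathsf m=p\,\delta(\theta_1)\,e^{-\int_{\theta_1}^\theta\mathrm{Tr}Y}\asymp p\,\delta(\theta)$$
is a nonnegative local martingale with bracket rate at most $C\mathsf m\,\delta(\theta)/(N^2\tau^4)$. Its initial value is at most $C\Lambda$, by (3.1).

Fix a terminal time $\theta$ and put $V=\delta(\theta)/(N^2\tau^3)$. By (3.2), $\delta(\theta')\le(\tau'/\tau)^2\delta(\theta)$ for $\theta'<\theta$. So, until it reaches a level $l$, $\mathsf m$ has bracket at most $ClV$. For $l=C'\Lambda(1+V)$ with $C'$ large, it reaches $l$ with probability at most $e^{-\Lambda}$. This gives (3.5) for $p$, and $\tilde p$ is treated identically. ∎

### 3.2 Exponential martingales

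Take $T=1$, so that $\delta_{ab}(1)=\Delta_{ab}$. Set
$$\Phi_a(\theta)=\log\det\big(A_a(\theta)A_a(\theta)^*+\eta_a(\theta)^2\big)-\frac{N\eta_a(\theta)^2}\tau,\qquad M_a(\theta)=2\,\mathrm{Re}\int_{\theta_1}^\theta\mathrm{Tr}(R_a\,\mathrm dB_a).$$
By (2.1) and Itô's formula,
$$\mathrm d\Phi_a=\mathrm dM_a-N(g_a-\eta_a/\tau)^2\mathrm d\theta,\qquad\mathrm d[M_a,M_b]=\mathrm{Tr}Y_{ab}\,\mathrm d\theta.$$
We stop $M_a$ when (3.4) first fails for the pair $(a,a)$, and define
$$w_a=e^{\nu_a(\Phi_a(\theta_1)-\Phi_a)}\delta_{aa}(\theta_1)^{\nu_a^2/2},\qquad Z_a(\theta)=w_a\,e^{\nu_aM_a(\theta)-\frac12\nu_a^2[M_a]_\theta}.$$
Here $w_a=1$ if $\theta_1=0$. Lemma 2.5(i) bounds $e^{\Phi_a(\theta_1)}$ by $\mathbb E[|\det A_a(1)|^2\mid\mathcal F_{\theta_1}]$, so $w_a$ is moderate. The stopped bracket is $\mathrm O(\log N)$, so $Z_a$ is a moderate martingale. Proposition 3.1 gives, w.o.p.,
$$[M_a,M_b]_\theta=\log\frac{\delta_{ab}(\theta_1)}{\delta_{ab}(\theta)}+\mathrm O\Big(\frac\Lambda{N\tau}\Big),\qquad Z_a(\theta)=e^{\nu_a(\Phi_a(\theta)-\Phi_a)}\delta_{aa}(\theta)^{\frac{\nu_a^2}2}\Big(1+\mathrm O\Big(\frac{\Lambda^2}{N\tau}\Big)\Big).\tag{3.6}$$

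## 4. Comparison of entry distributions

We use the following entrywise form of the bulk local law for deformed i.i.d. matrices [CEHS]. Assume (A1) and (A2) for $D+X$. Let $\mathcal G$ be associated with $(D+X,\eta)$. Let $\mathcal M$ be the same matrix for $(D,\eta')$, where $\eta'>\eta$ solves $\eta'=\eta+\eta'\langle(DD^*+\eta'^2)^{-1}\rangle$. Then for fixed $\epsilon>0$ and $N^{-1+\epsilon}\le\eta\le1$, w.o.p.
$$\max_{k,l}|\mathcal G_{kl}-\mathcal M_{kl}|\le N^{\epsilon/4}(N\eta)^{-1/2}.\tag{4.1}$$
Assumption (A2) places zero in the bulk of the Hermitized spectrum, and it gives $\|\mathcal M\|\le C_0$.

### 4.1 Interpolation

We consider observables $\Psi=f(\int V_x\,\mathrm d\sigma(x))$. Each $V_x$ is a uniformly moderate constant multiple of a product of factors $\det(AA^*+\eta^2)^\nu$, with $\eta\ge N^{-2}$. The function $f$ is the identity or
$$f_Q(y)=\frac{y^2}{y+Q},\qquad Q\ge1.$$
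These functions are increasing, convex and 1-Lipschitz, and satisfy $|y^kf^{(k)}(y)|\le C_kf(y)$. Sampling polynomially many independent points from $\sigma$ changes $\mathbb E\Psi$ by an arbitrarily small power of $N$. We may therefore treat the integral as such a finite sum, and use union bounds.

Given two entry laws $\xi^0,\xi^1$, let each entry have law $\xi^1$ with probability $s$ and law $\xi^0$ otherwise. The resulting matrices satisfy (A1). Let $\Psi^{ij}(e)$ be the observable when the $(i,j)$ entries of the noise are replaced by the vector $e$. Then
$$\partial_s\mathbb E\Psi=\sum_{i,j}\mathbb E\big[\Psi^{ij}(\xi^1/\sqrt N)-\Psi^{ij}(\xi^0/\sqrt N)\big].\tag{4.2}$$
Adding a number $e$ to $A_{ij}$ multiplies $\det(AA^*+\eta^2)$ by exactly
$$|1+eR_{ji}|^2+|e|^2P_{ii}\tilde P_{jj}.\tag{4.3}$$
In particular the terms in (4.2) are moderate, and we may assume $\|e\|_\infty\le N^{-0.49}$.

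Suppose that the entries of all the resolvents are w.o.p. bounded by some $\beta\in[1,N^{0.01}]$. By the resolvent expansion, they remain $\mathrm O(\beta)$ when the $(i,j)$ entry is changed, and $\Psi^{ij}(0)\asymp\Psi$. By (4.3), the Taylor term of degree $k$ in $\Psi^{ij}(e)$ is a combination of monomials in $e,\bar e$ with total weight $\mathrm O(\beta^k\Psi)$. The remainders after degree four contribute $\mathrm O(N^{-1/3})\mathbb E\Psi$ to (4.2).

### 4.2 Adding a Gaussian component

Let $\theta_1=1-\tau_*$. Given $\xi$, take an independent $\zeta$ equal to $\theta_1^{-3/2}$ with probability $\theta_1^3$, and to zero otherwise. Choose the entries of $\sqrt NX'$ distributed as $\zeta\xi$. Then the entries of $A_a(1)$ match those of $A_a$ in all joint moments up to order three, and their normalized fourth moments differ by $\mathrm O(\tau_*)$. Put $\varepsilon'=\varepsilon/10$ and $\omega=N^{-1-\varepsilon'}$.

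**Lemma 4.1.** *If every $\eta$ in $\Psi$ lies in $[\omega,2\omega]$, then the expectations of $\Psi$ for $(A_a)$ and for $(A_a(1))$ agree up to a factor $1+\mathrm O(N^{-\varepsilon'})$ and a negligible term.*

*Proof.* By (4.1), all resolvent entries are $\mathrm O(1)$ at $\eta=N^{-1+\varepsilon'}$. The function $\eta\,\mathrm{Im}\,\mathcal G_{kk}$ is increasing in $\eta$, and
$$|\partial_\eta\mathcal G_{kl}|\le\eta^{-1}(\mathrm{Im}\,\mathcal G_{kk}\,\mathrm{Im}\,\mathcal G_{ll})^{1/2}.$$
We can therefore take $\beta=CN^{2\varepsilon'}$. The terms of degree at most three cancel in (4.2). Those of degree four give $\mathrm O(\beta^4\tau_*)\mathbb E\Psi$. Gronwall's lemma concludes. ∎

### 4.3 The fourth cumulant

Let $\mathbb E^{\rm G}$ be the expectation when $X'$ is replaced by a Gaussian family with the same covariance.

**Lemma 4.2.** *Let $\theta_1=1-\tau_*$, with $\varepsilon$ small. Estimate (3.3) holds with $\Lambda=\tau_*^{-C_1}$, for an absolute constant $C_1$. Moreover, up to negligible terms,*
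$$\mathbb E\prod_aw_a=\exp\Big(\frac12\sum_{a,b}(\nu_a\nu_b-\nu_a\mathbf 1_{a=b})\kappa_{ab}q_{ab}+\mathrm O(\tau_*)\Big)\,\mathbb E^{\rm G}\prod_aw_a,\tag{4.4}$$
$$\mathbb Ef_Q\Big(\int w_x\,\mathrm d\sigma\Big)\le C\,\mathbb E^{\rm G}f_Q\Big(\int w_x\,\mathrm d\sigma\Big).\tag{4.5}$$

*Proof.* Interpolate between the Gaussian law and the law of $X'$. Now $\eta\asymp\tau_*$, so all resolvents have operator norm at most $\beta=C/\tau_*$. The terms of degree at most two cancel in (4.2).

In the remaining Taylor coefficients, we put the $(i,j)$ entry back. In degree four this costs $N^{-1/2}\beta^C\mathbb E\Psi$ in total. The total cost in degree three is the same, because the entry is centered and independent of the rest, so its linear contribution vanishes.

By (4.3), a term of degree three contains either three factors of type $R_{ji}$ or $\bar R_{ji}$, or one such factor times $P_{ii}\tilde P_{jj}$. The factors may come from different matrices. The operator norm bound gives
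$$\sum_{i,j}|R_{ji}|^3\le N\beta^3,\qquad\Big|\sum_{i,j}R_{ji}P_{ii}\tilde P_{jj}\Big|\le N\beta^3,\qquad\sum_{i,j}|R_{ji}|\le N^{3/2}\beta.\tag{4.6}$$
So all terms of degree three, and all terms of degree four containing $R$, contribute $\mathrm O(N^{-1/2}\beta^C)\mathbb E\Psi$.

Only the degree four terms built from $\pi_a=P_a(\theta_1)_{ii}\tilde P_a(\theta_1)_{jj}$ remain. By (4.1) and rescaling, $\pi_a=(P_a)_{ii}(\tilde P_a)_{jj}+\mathrm O(N^{-1/4})$ w.o.p. These terms are therefore $\mathrm O(\mathbb E\Psi)$, which proves (4.5). For $\Psi=\prod w_a$ they come from the expression
$$\frac12\sum_{a,b}(\nu_a\nu_b-\nu_a\mathbf 1_{a=b})\,|e_a|^2|e_b|^2\,\pi_a\pi_b\,\Psi.$$
The two expectations of $N^2|e_a|^2|e_b|^2$ differ by $\kappa_{ab}+\mathrm O(\tau_*)$. Summing over $i,j$ and integrating in $s$ gives (4.4).

For (3.3), let $F$ be $N$ times the real or imaginary part of $g_a(\theta_1)-\bar g_a$, or of an entry of $Y(\theta_1)-\bar Y(\theta_1)$. In the Gaussian case, apply Proposition 3.1 to the flow started at time zero, with $\Lambda=2\log^3N$. Replacing its random $\eta$ by the deterministic one, we obtain $\|F\|_{L^{2k}}\le C_k\beta^C$.

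A derivative of $F$ of order $l$ in the $(i,j)$ entry is a sum of products of $l$ entries of matrices of norm at most $\beta^3$. Among the $2l$ indices, $l$ equal $i$ and $l$ equal $N+j$. The bounds (4.6) therefore apply to the observable $F^{2k}$ as well. They give
$$|\partial_s\mathbb EF^{2k}|\le C_k\beta^C\,\mathbb E(\beta^C+|F|)^{2k-1},$$
with $C$ independent of $k$. Hence $\|F\|_{L^{2k}}\le C_k\beta^C$ for all $s$ and $k$. Markov's inequality gives (3.3). ∎

## 5. Singular statistics

Set
$$K=N^{\mathfrak s},\qquad K_0=K^{1/4},\qquad K_1=K^{1/3},\qquad K_2=K^{1/16},\qquad\theta_0=1-K_0/N.$$
Choose $\varepsilon$ so small that $\Lambda=\tau_*^{-C_1}\le K^{1/100}$.

### 5.1 Decoupling

Let $0\le t'\le N^{-2-\varepsilon'}$ and $W_a=u_{\nu_a}(t',A_a(1))$. For $t'=0$ this is $|\det A_a(1)|^{\gamma_a}$.

**Proposition 5.1.** *Assume $\Delta_{ab}\ge K/N$ for $a\ne b$. For either value of $\theta_1$, up to a negligible term,*
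$$\mathbb E\Big[\prod_a\frac{W_a}{\mathcal A_a}\,\Big|\,\mathcal F_{\theta_0}\Big]=\prod_aZ_a(\theta_0)\,\big(1+\mathrm O(K^{-1/40}+N^2t')\big).$$

*Proof.* Consider the martingales $U_a(\theta)=u_{\nu_a}(t'+(1-\theta)/N,A_a(\theta))/\mathcal A_a$. They are moderate by (2.3).

*First step: one determinant.* Apply Proposition 3.1 at time $\theta_0$, with lifetime $\theta_0+K_2/N$. This gives $\eta\asymp K_2/N$ for which the numbers $\chi_j=\eta^2/(\lambda_j+\eta^2)$ satisfy
$$\sum_j\chi_j=N\eta g\le CK_2,\qquad\sum_j\chi_j^2=N\eta^2p\ge cK_2.$$
Hence $m\asymp K_2$ of the $\chi_j$ are bounded below, so that $\lambda_m\le CK_2^2/N^2$. For $t=t'+K_0/N^2$ we get $\sum_{j\le m}\lambda_j/t\le CK_2^3/K_0$.

Next use the lifetime $T=1$, and apply Proposition 2.4 with $s=\eta_a(\theta_0)^2$. By (3.4), $\mathsf h\asymp K_0$, $\mathsf b=\mathrm O(\Lambda)$, and
$$t^2\mathrm{Tr}H^2=\frac{\langle H_a^2\rangle}{N\delta_{aa}(\theta_0)}\big(1+\mathrm O(\Lambda/K_0)\big).$$
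Also $s/t=Ns/(1-\theta_0)+\mathrm O(N^2t')$. Comparing with (3.6), we find that w.o.p.
$$U_a(\theta_0)=Z_a(\theta_0)\big(1+\mathrm O(K^{-1/40}+N^2t')\big).\tag{5.1}$$

*Second step: the cross brackets.* Let $\theta\in[\theta_0,1)$ and $t=(1-\theta)/N$. Write $A_a(\theta)=\sum_j\sqrt{\lambda_j}\,\mathsf u_j\mathsf v_j^*$. By unitary invariance and Lemma 2.3,
$$\mathrm dU_a=2U_a\,\mathrm{Re}\,\mathrm{Tr}(\Gamma_a\mathrm dB_a),\qquad\Gamma_a=\sum_j\varrho_j\mathsf v_j\mathsf u_j^*,\qquad0\le\varrho_j\le\nu_a\min(t^{-1/2},\lambda_j^{-1/2}).$$
The drift of $\Pi=\prod_aU_a$ is thus $\Pi\,\mathsf D\,\mathrm d\theta$, where $\mathsf D=2\sum_{a<b}\mathrm{Re}(\rho_{ab}\langle\Gamma_a\Gamma_b^*\rangle)$.

Put $\tau_1=K_1/N$ and use the lifetime $T=1+\tau_1$. Throughout $[\theta_0,1]$ its characteristics satisfy $\eta\asymp\tau_1$. Also $\delta_{ab}(T)\ge\Delta_{ab}-C\tau_1\ge K/(2N)$. Define $\chi_j$ as before with this $\eta$, and use primes for the index $b$. The matrix
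$$O_{jk}=\tfrac12\big(|\mathsf u_j^*\mathsf u_k'|^2+|\mathsf v_j^*\mathsf v_k'|^2\big)$$
is doubly stochastic. Since $K=K_1^3$, Proposition 3.1 gives w.o.p.
$$\sum_j\chi_j+\sum_k\chi'_k\le CK_1,\qquad\sum_{j,k}O_{jk}\chi_j\chi_k'\le CN\tau_1^2(p+\tilde p)\le\frac{C\Lambda}{K_1}.$$
Distinguishing $\lambda_j\le\eta^2$ from $\lambda_j>\eta^2$, we have $\varrho_j\le C(t^{-1/2}\chi_j+\tau_1^{-1}\sqrt{\chi_j})$. By Cauchy-Schwarz,
$$\sum O_{jk}\chi_j\sqrt{\chi_k'}\le C\sqrt\Lambda,\qquad\sum O_{jk}\sqrt{\chi_j\chi_k'}\le CK_1.$$
The mixed terms are at most the geometric mean of the bounds for the other two. Consequently
$$|\mathrm{Tr}\,\Gamma_a\Gamma_b^*|\le\sum_{j,k}O_{jk}\varrho_j\varrho_k'\le C\Big(\frac\Lambda{K_1t}+\frac{K_1}{\tau_1^2}\Big),\qquad|\mathsf D|\le C\Big(\frac\Lambda{K_1(1-\theta)}+\frac1{\tau_1}\Big).\tag{5.2}$$
For any fixed $k$, the integral of this bound over $[\theta_0,1-N^{-k}]$ is $\mathrm O(K^{-1/12})$.

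*Third step: exceptional events and the last instants.* We always have $|\mathsf D|\le Ct^{-1/2}\max_a\|A_a(\theta)^{-1}\|$. The norm $\|A^{-1}\|_{\rm HS}^2$ is the sum of the inverse squared distances from each row to the span of the others. Conditionally on the other rows and on $X'$, such a distance is the modulus of a complex Gaussian variable with variance at least $\tau_*/(2N)$. Hence $\mathbb E\|A_a(\theta)^{-1}\|^{3/2}\le N^C$.

By Hölder's inequality, any event $E$ satisfies
$$\mathbb E[\Pi|\mathsf D|\mathbf 1_E]\le N^C(1-\theta)^{-1/2}\,\mathbb P(E)^{1/6}.$$
So the failure of (5.2), and the times after $1-N^{-k}$, contribute $\mathrm O(N^{C-k/2})$ in $L^1$. Gronwall's lemma for $\theta\mapsto\mathbb E[\Pi(\theta)\mid\mathcal F_{\theta_0}]$ now gives
$$\mathbb E[\Pi(1)\mid\mathcal F_{\theta_0}]=\Pi(\theta_0)\big(1+\mathrm O(K^{-1/12})\big)$$
up to a negligible term. Together with (5.1), this proves the proposition. ∎

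### 5.2 Proof of Theorem 1.1

The product $\prod_aZ_a$ equals $\prod_aw_a$, times the stochastic exponential of $\sum_a\nu_aM_a$, times $\exp\sum_{a<b}\nu_a\nu_b[M_a,M_b]$. Moreover $\delta_{ab}(\theta_0)=\Delta_{ab}(1+\mathrm O(K_0/K))$. Proposition 5.1 and (3.6) therefore give, up to a negligible term,
$$\mathbb E\prod_a\frac{W_a}{\mathcal A_a}=\mathbb E\Big[\prod_aw_a\Big]\prod_{a<b}\Big(\frac{\delta_{ab}(\theta_1)}{\Delta_{ab}}\Big)^{\nu_a\nu_b}\big(1+\mathrm O(N^{-c})\big).\tag{5.3}$$
With $\theta_1=0$, this is the theorem for Gaussian entries. With $\theta_1=1-\tau_*$, the law of $X'$ enters only through $\mathbb E\prod w_a$. By (4.4) and the Gaussian case, the stated formula holds for $\mathbb E\prod_au_{\nu_a}(t',A_a(1))$, for every $t'\le N^{-2-\varepsilon'}$.

It remains to remove the Gaussian component. Write $V^{(\eta)}=\prod_a\det(A_aA_a^*+\eta^2)^{\nu_a}$. For the family $(A_a(1))$, Lemma 2.5(i) with $t'=N^{-2-\varepsilon'}$ gives
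$$V^{(0)}\le V^{(\omega)}\le V^{(2\omega)}\le e^{CN^{-\varepsilon'}}\prod_au_{\nu_a}(t',A_a(1)).\tag{5.4}$$
So the formula holds for $\mathbb EV^{(\omega)}$ and $\mathbb EV^{(2\omega)}$ in that model. By Lemma 4.1, it holds for both in the original model too.

Finally, let $\chi_{a,j}=\omega^2/(\lambda_{a,j}+\omega^2)$. Then
$$1-\frac{V^{(0)}}{V^{(\omega)}}=1-\prod_{a,j}(1-\chi_{a,j})^{\nu_a}\le C\sum_{a,j}\nu_a\chi_{a,j}\le C\Big(\prod_{a,j}(1+3\chi_{a,j})^{\nu_a}-1\Big).$$
In other words, $0\le V^{(\omega)}-V^{(0)}\le C(V^{(2\omega)}-V^{(\omega)})$. Taking expectations concludes the proof. ∎

## 6. Convergence to the Gaussian multiplicative chaos

We work under the hypotheses of Theorem 1.4, with $\nu=\gamma/2$. Since $\rho$ is continuous, the processes of Section 3 have jointly measurable versions indexed by $x\in\mathcal X$.

### 6.1 Uniform integrability

**Proposition 6.1.** *There are $c,C>0$ such that, for all Borel sets $F\subset\mathcal X$ and all $L,Q\ge1$,*
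$$\limsup_{N\to\infty}\mathbb Ef_Q(\mu_N(F))\le C\Big(L^{-c}\sigma(F)+\frac LQ\iint_{F^2}\Delta_0^{-\alpha}\,\mathrm d\sigma\,\mathrm d\sigma\Big).$$

*Proof.* Choose $\alpha_0\in(\nu^2/2,\alpha)$, and then $\mathfrak s$ so small that $K^{\nu^2+\alpha}N^{\alpha_0-\alpha}\to0$. For either value of $\theta_1$, let $\hat\mu=\mathcal A_x^{-1}|\det A_x(1)|^\gamma\sigma$. Split $\hat\mu=\mu_{\rm good}+\mu_{\rm bad}$ according to whether the event
$$J_x=\{Z_x(\theta)\le L(1-\theta)^{-\alpha_0}\text{ for all }\theta\in[\theta_1,\theta_0]\}$$
holds.

*First step: the discarded mass.* Fix $\lambda>0$ with $(1+\lambda)\nu^2/2<\alpha_0$. Let $\hat Z_x$ be the martingale $Z_x$ with $\nu$ replaced by $(1+\lambda)\nu$. Its mean is bounded, by (5.3) with $n=1$ and Theorem 1.1.

Our stopping rule gives $\hat Z_x\ge cZ_x^{1+\lambda}(1-\theta)^{\lambda(1+\lambda)\nu^2/2}$. At the first violation of the barrier we thus have $Z_x\le CL^{-\lambda}(1-\theta_1)^c\hat Z_x$. Optional stopping and Proposition 5.1 yield
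$$\mathbb E\mu_{\rm bad}(F)\le CL^{-\lambda}(1-\theta_1)^c\sigma(F)+\mathrm o(1).\tag{6.1}$$

*Second step: the second moment.* Suppose first that $\Delta=\Delta(x,y)\ge K/N$, and put $\theta'=\max(\theta_1,1-\Delta)$. By (3.2) and (3.4), w.o.p. the bracket $[M_x,M_y]$ changes by $\mathrm O(1)$ on $[\theta',\theta_0]$. So Proposition 5.1 bounds the conditional mean, given $\mathcal F_{\theta'}$, of the product of the two densities by $CZ_x(\theta')Z_y(\theta')$, up to a negligible term. If $\theta'=\theta_1$, this is $Cw_xw_y$. Otherwise, $J_x$ requires the $\mathcal F_{\theta'}$-measurable event $Z_x(\theta')\le L\Delta^{-\alpha_0}$.

Suppose next that $\Delta<K/N$. Use Cauchy-Schwarz, Proposition 5.1 with the single exponent $2\gamma$, and (3.6). They bound the conditional mean given $\mathcal F_{\theta_0}$ by $CK^{\nu^2}Z_x(\theta_0)Z_y(\theta_0)$, up to a negligible term. On $J_x$ we have $Z_x(\theta_0)\le LN^{\alpha_0}$. These pairs have $\sigma\otimes\sigma$-measure $\mathrm O((K/N)^\alpha)$, so they contribute $\mathrm o(1)$.

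Altogether, up to a term tending to zero in $L^1$,
$$\mathbb E[\mu_{\rm good}(F)^2\mid\mathcal F_{\theta_1}]\le C\Big(\int_Fw\,\mathrm d\sigma\Big)^2+CL\iint_{F^2}\mathbf 1_{\Delta_0<1-\theta_1}\,\Delta_0^{-\alpha_0}\,w_y\,\mathrm d\sigma\,\mathrm d\sigma.\tag{6.2}$$

*Third step: conclusion.* For $\theta_1=0$, (6.1) and (6.2) prove the claim for Gaussian entries, since $f_Q(y+y')\le y^2/Q+y'$.

For $\theta_1=1-\tau_*$, the right side of (6.1) and the last term of (6.2) tend to zero in mean. As $f_Q(y)\asymp\min(y,y^2/Q)$, we obtain
$$\mathbb Ef_Q(\hat\mu(F))\le C\,\mathbb Ef_Q\Big(\int_Fw\,\mathrm d\sigma\Big)+\mathrm o(1)\le C\,\mathbb E^{\rm G}f_Q\Big(\int_Fw\,\mathrm d\sigma\Big)+\mathrm o(1)\le C\,\mathbb E^{\rm G}f_Q(\hat\mu(F))+\mathrm o(1).$$
The second inequality is (4.5). The third is Jensen's inequality, because $\int_Fw\,\mathrm d\sigma$ approximates $\mathbb E[\hat\mu(F)\mid\mathcal F_{\theta_1}]$ in $L^1$. So the claim holds for $\hat\mu$.

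For the original entries, bound $|\det A(x)|^\gamma$ by $V^{(\omega)}$. Apply Lemma 4.1, and remove the regularization by (5.4). The two normalizations are comparable by Theorem 1.1. ∎

Letting $Q\to\infty$ and then $L\to\infty$ shows that $\mu_N(\mathcal X)$ is uniformly integrable. Next, sum the proposition with $Q=1$ over cubes of side $3r$ centered on $r\mathbb Z^d$. These cubes have bounded overlap, and any two points at distance less than $r$ lie in a common cube. Letting $r\to0$ and then $L\to\infty$, we get
$$(\mu_N\otimes\mu_N)(|x-y|<r)\to0\quad\text{in probability, as }N\to\infty\text{ and then }r\to0.\tag{6.3}$$

### 6.2 Proof of Theorem 1.4

Attach independent uniform marks in $[0,1]$ to the positions $(i,j)$. Let $\mathcal H_\theta$ be generated by the marks and by the entry fields with mark at most $\theta$. Put
$$\bar W_x^\gamma=\frac{|\det A(x)|^\gamma}{\mathbb E|\det A(x)|^\gamma},\qquad U^\gamma_{\theta,x}=\mathbb E[\bar W^\gamma_x\mid\mathcal H_\theta].$$

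A product of such conditional expectations is computed with replicas, in which the entries with mark above $\theta$ are resampled independently. The replicas form a family satisfying (A1). Between two different replicas, $\rho$ becomes $\theta\rho$, and $\kappa$ becomes $\kappa_\theta=\theta\kappa+\theta(1-\theta)|\rho|^2$. If the replicas have different parameters $\theta$, the smaller one is used. Define
$$\mathcal C_\theta=\lim_N\tfrac14\big(-\log\det(1-\theta Y)+\kappa_\theta q\big).$$
For $\theta<1$ different replicas are separated, since $\det(1-\theta Y)\ge(1-\theta)^2$. By Theorem 1.1, a joint moment of normalized determinants converges to $\exp\sum_{a<b}\gamma_a\gamma_b\,\mathcal C_\bullet(x_a,x_b)$. Here $\mathcal C_\bullet$ is $\mathcal C$ for distinct points in one replica, and $\mathcal C_\theta$ across replicas.

Expanding the squares, we deduce that for $x\ne y$ and integers $k\ge1$, in $L^2$,
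$$\mathbb E[\bar W^\gamma_x\bar W^\gamma_y\mid\mathcal H_\theta]-e^{\gamma^2(\mathcal C-\mathcal C_\theta)(x,y)}\,U^\gamma_{\theta,x}U^\gamma_{\theta,y}\to0,\tag{6.4}$$
$$U^\gamma_{\theta,x}-e^{-\binom k2(\gamma/k)^2\mathcal C_\theta(x,x)}\big(U^{\gamma/k}_{\theta,x}\big)^k\to0.\tag{6.5}$$

*First step: the regularized measures.* All moments of the $U$'s are bounded in $N$. By (6.5), their joint moments with nonnegative rational exponents reduce to integer moments, which replicas compute. The joint Laplace transform of the $\log U^\gamma_{\theta,x}$ therefore converges to a Gaussian one on a dense subset of the positive orthant. This gives, in finite-dimensional distributions,
$$U^\gamma_{\theta,x}\to e^{\gamma h_\theta(x)-\frac{\gamma^2}2\mathcal C_\theta(x,x)},$$
where $h$ is centered Gaussian with covariance $\mathcal C_{\theta\wedge\theta'}$.

Fix a continuous $\varphi\ge0$. Put $m=\mu_N(\varphi)$ and $m_\theta=\mathbb E[m\mid\mathcal H_\theta]$. Sampling $k$ points from $\sigma$ approximates $m_\theta$ within $C_\theta k^{-1/2}$ in $L^2$. Hence $m_\theta$ converges in law to
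$$\int\varphi\,e^{\gamma h_\theta-\frac{\gamma^2}2\mathcal C_\theta(x,x)}\,\mathrm d\sigma.$$
This limit is a martingale in $\theta$. It is uniformly integrable by Proposition 6.1 and Jensen's inequality. As $\theta\to1$ it therefore converges to the integral of $\varphi$ against the GMC with covariance $\mathcal C$, whose law does not depend on the approximation [Kah, Sha].

*Second step: removing the regularization.* Let
$$m'=\Big(\iint_{|x-y|\ge r}\varphi(x)\varphi(y)\,\mathrm d\mu_N\,\mathrm d\mu_N\Big)^{1/2}\le m.$$
By (6.3) and uniform integrability, $\mathbb E(m-m')\to0$ as $N\to\infty$ and then $r\to0$. On $\{|x-y|\ge r\}$ we have $|\mathcal C-\mathcal C_\theta|\le C_r(1-\theta)$. So (6.4) gives, up to a term tending to zero in $L^1$,
$$\mathbb E[(m'-m_\theta)^2\mid\mathcal H_\theta]\le C_r(1-\theta)\,m_\theta^2+2m_\theta\,\mathbb E[m-m'\mid\mathcal H_\theta].$$
The variables $m_\theta$ are tight. Letting $N\to\infty$, then $\theta\to1$, then $r\to0$, we conclude that $m-m_\theta\to0$ in probability. Thus $\mu_N(\varphi)$ has the stated limit for every continuous $\varphi\ge0$, which proves the theorem. ∎

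### 6.3 Proof of Corollary 1.5

In the first case, (1.1) gives $\Delta\ge c(|z-w|^2+|t-s|)$ on $\mathcal X$. The energy condition then holds for every $\alpha<2$. In the third case $\Delta=1-e^{-|x-y|^2}$, and every $\alpha<d/2$ is allowed.

In the second case, divide $A(z,t)$ by $\sqrt t$. Then $\rho=\sqrt{s/t}$ for $s\le t$, and $Y$ converges because $D_N$ does. For $\rho\in[0,1]$, put $\bar p=(p+\tilde p)/2$ and
$$e=1-\mathrm{Re}\,r-\bar p=\frac1{4N}\|\mathcal G_a-\mathcal G_b\|_{\rm HS}^2.$$
From (1.2),
$$\Delta\ge(1-\rho\,\mathrm{Re}\,r)^2-\rho^2\bar p^2=(1-\rho+\rho e)(1-\rho+\rho e+2\rho\bar p).$$
Assumption (A2) gives $\bar p\ge c$. It also bounds $\|\mathcal G_a^{-1}\|$, so the resolvent identity gives $e\ge cN^{-1}\|D_a-D_b\|_{\rm HS}^2$. Hence $\Delta\ge c(|z-w|^2+|t-s|)$ again.

The functions $q$ are equicontinuous, so they converge along subsequences. Their limit does not affect $\mathcal C$, since $\kappa=0$. Theorem 1.4 therefore applies for all $\gamma<4$. ∎
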